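# The iteration complexity of $\ell_\infty$ regression and linear programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve $\ell_\infty$ regression in $d$ variables to accuracy $1+\epsilon$ with $\tilde O((d/\epsilon)^{1/3})$ weighted least squares solves, improving $\tilde O(d^{1/3}\epsilon^{-2/3})$. For large $p$, we solve $\ell_p$ regression to high accuracy with $\tilde O((pd)^{1/3})$ solves. We also prove matching unconditional lower bounds. Every randomized algorithm with $\mathrm{poly}(d)$ memory needs $d^{-o(1)}\min\{(d/\epsilon)^{1/3},\sqrt d\}$ passes over the rows. In particular, the $\sqrt d$ iteration count of the Lee–Sidford interior point method is optimal for linear programming in this model, up to $d^{o(1)}$.

## 1. Introduction

Given $A\in\mathbb R^{n\times d}$ and $b\in\mathbb R^n$, a *$(1+\epsilon)$-solution* of $\ell_p$ regression is a point $x$ with $\|Ax-b\|_p\le(1+\epsilon)\,\mathrm{OPT}_p$, where $\mathrm{OPT}_p=\min_x\|Ax-b\|_p$. A *solve* is a linear system in $A^\top DA$ with $D$ positive diagonal. The notation $\tilde O$ hides factors polylogarithmic in $n$, $1/\epsilon$ and finite $p$.

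### Previous results

**Finite $p\ge2$.** Adil, Kyng, Peng and Sachdeva [AKPS19] obtained $\tilde O_p(n^{(p-2)/(3p-2)})$ solves. Ene, Nguyen and Vladu [ENV25], the starting point of this paper, obtain $\tilde O(p^2n^{(p-2)/(3p-2)})$ by iteratively reweighted least squares (IRLS). Adil and Sachdeva [AS20] obtain about $p\,n^{1/3}$. Jambulapati, Liu and Sidford [JLS22] obtain $\tilde O(\mathrm{poly}(p)\,d^{(p-2)/(3p-2)})$.

**$p=\infty$.** Following [CKM+11, CMMP13, EV19, CJJ+20], the best bound polynomial in $1/\epsilon$ is $\tilde O(d^{1/3}\epsilon^{-2/3})$ [JLS22]. It remains the benchmark in [MP26]. Lee and Sidford [LS19] solve general linear programs with $\tilde O(\sqrt d)$ solves. Liu, Song, Zhang, Zhang and Zhou [LSZ+23] implement this in $\tilde O(\sqrt d)$ passes with $\tilde O(d^2)$ words.

**Lower bounds.** There are lower bounds for particular interior point methods [TY96, BCLL18], for abstract ball oracles [CJJ+20], and for matrix-vector queries [WF26]. None of them constrains general reweighting algorithms. The streaming bound of [AKZ19] for linear programs gives at most logarithmically many passes in $n$. The polynomial pass bounds of [ACK19] for graph problems require subquadratic memory, which cannot hold $A^\top DA$. I know of no earlier pass lower bound that is polynomial in $d$ and allows arbitrary polynomial memory.

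### The model

A *pass algorithm* reads the rows $(a_i,b_i)$ repeatedly in a fixed order. It keeps a bounded number of bits between rows, and its final state determines its output. Computation and random bits are free. It must succeed with probability at least $2/3$.

With $\mathrm{poly}(d)$ memory, one pass can form and solve a weighted least squares problem to polynomially many bits. Each weight may depend arbitrarily on its row and on all earlier iterates and Hessians. A pass can also compute derivatives of any fixed order, or sample $\mathrm{poly}(d)$ rows. Pass lower bounds are therefore iteration lower bounds for IRLS, Newton and tensor methods, Lewis-weight interior point methods, and row-sampling methods.

### New results

**Theorem 1 (algorithm).** There is an absolute constant $C_0$ such that, for $0<\epsilon\le1/2$, a $(1+\epsilon)$-solution can be found with high probability using

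- (a) $\tilde O((pd)^{1/3})$ solves, if $C_0\ln(n/\epsilon)\le p<\infty$;
- (b) $\tilde O((d/\epsilon)^{1/3})$ solves, if $p=\infty$.

The same bounds hold deterministically for passes. The memory is $O(d^2\log n)$ real numbers. If $n$, $1/\epsilon$, finite $p$ and the bit length of the entries are $\mathrm{poly}(d)$, then $\mathrm{poly}(d)$ bits suffice.

For smaller $p\ge2$, the solve bound in (a) already follows from [JLS22].

**Theorem 2 (lower bound).** For all $c,\delta>0$ there is $C$ such that the following holds for all large $d$ and all $0<\epsilon\le1/20$. A pass algorithm with $d^c$ bits that finds $(1+\epsilon)$-solutions of $\ell_\infty$ regression needs at least
$$d^{-\delta}\min\{(d/\epsilon)^{1/3},\ \sqrt d\}$$
passes, even when $n\le d^C$ and the entries have $O(\log d)$ bits.

This matches Theorem 1 for $\epsilon\ge d^{-1/2}$, and it matches the interior point bound for smaller inverse-polynomial $\epsilon$.

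**Corollary 3.** Fix $c,\delta>0$, and allow $d^c$ bits and $n=\mathrm{poly}(d)$ rows.

- (a) Linear programming to additive error $d^{-1/2}$ needs $d^{1/2-\delta}$ passes. This holds even if the feasible region lies in a ball of radius $\mathrm{poly}(d)$ and contains a known ball of radius $1/\mathrm{poly}(d)$, as assumed in [LSZ+23].
- (b) There is $C'$ such that, for $p\ge C'\log d$, finding a $(1+1/p)$-solution of $\ell_p$ regression needs $d^{-\delta}\min\{(pd)^{1/3},\sqrt d\}$ passes.

**Theorem 4 (fixed $p$).** Fix $c\ge1$, $p>2c$ and $K\ge1$. With $d^c$ bits, finding a $K$-approximate solution of $\ell_p$ regression needs $\tilde\Omega(d^{(p-2c)/(3p+4)})$ passes.

**Scope.** The lower bounds use tall instances. They do not address $n=O(d)$ or running time. For fixed $p$, Theorem 4 does not reach the exponent $(p-2)/(3p-2)$, although both exponents are $1/3-O(1/p)$.

## 2. The algorithm

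We use ball acceleration as a black box. Write $\|v\|_M^2=v^\top Mv$.

**Fact 5** ([CJJ+20, Theorems 6 and 9]). Let $M\succ0$, and let $f:\mathbb R^d\to\mathbb R$ be twice differentiable with $L_1M\preceq\nabla^2f\preceq L_2M$, where $L_1>0$. Suppose $\nabla^2f(x)\preceq3\nabla^2f(y)$ whenever $\|x-y\|_M\le\varrho$. Suppose we are given a point within $M$-distance $R\ge\varrho$ of the minimizer. Then we can find one within distance $\zeta\le\varrho$ using
$$(R/\varrho)^{2/3}\,\mathrm{polylog}\big(2L_2R/(L_1\zeta)\big)$$
gradient evaluations, Hessian evaluations, and linear systems in $\nabla^2f(y)+\lambda M$ with $\lambda\ge0$.

The bound $d^{1/3}\epsilon^{-2/3}$ corresponds to $R/\varrho\approx p\sqrt d$, where $p\approx1/\epsilon$. We maintain a metric in which $R/\varrho\approx\sqrt{pd}$. The reason this is possible is that slack ratios relative to a weighted analytic center are at most $O(p)$ and have weighted mean $O(1)$. Their second moment is therefore $O(p)$.

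### Notation

We may assume $A$ has full column rank, by keeping a maximal independent set of columns. We may assume $\mathrm{OPT}_p>0$, since otherwise least squares solves the problem.

List each row with both signs, and write $r_i(x)=a_i^\top x-b_i$ for $i\in[2n]$. Put $\Lambda=C_0\ln(n/\epsilon)$, where $C_0$ is a sufficiently large constant. For $p\ge\Lambda$ define
$$F(x)=\|Ax-b\|_p^p=\sum_i r_i(x)_+^p,\qquad F^*=\min F,\qquad \mathcal K(t)=\{x:F(x)\le F^*+t\}.$$
A *scale* for a point $z$ is a number $\nu>0$ with $e^{-5}\le F(z)/\nu^p\le e^{-4}$. The corresponding *slacks* are $s_i(x)=\nu-r_i(x)$.

A matrix $M=A^\top DA$ is *admissible* if $D$ is diagonal and the diagonal entries of $\nu^2D$ lie between $(np/\epsilon)^{-O(1)}$ and $(np/\epsilon)^{O(1)}$.

### One phase

**Lemma 6.** Let $p\ge\Lambda$ and $\epsilon\le\gamma\le1$. Suppose we have a point $z$, a scale $\nu$ for $z$, an admissible $M$, and a number $1\le R\le\mathrm{poly}(np/\epsilon)$ such that
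$$z\in\mathcal K(\gamma F(z)),\qquad \|a_i\|_{M^{-1}}\le s_i(z)\ \ \forall i,\qquad \operatorname{diam}_M\mathcal K(\gamma F(z))\le R. \tag{1}$$
With $\tilde O(R^{2/3})$ solves we can find $z'$ and an admissible $M'$ such that
$$z'\in\mathcal K(\gamma F(z)/16),\qquad \|a_i\|_{M'^{-1}}\le s_i(z')\ \ \forall i,\qquad \operatorname{diam}_{M'}\mathcal K(10\gamma F(z))=\tilde O(\sqrt{pd}). \tag{2}$$
The last bound does not depend on $R$.

*Proof.* Rescale $(A,b)$ so that $\nu=1$. Put $\sigma_i=s_i(z)$ and $\mathcal K=\mathcal K(10\gamma F(z))$. Every $x\in\mathcal K$ has $F(x)\le11e^{-4}\le e^{-1}$, and hence
$$1/(2p)\le s_i(x)\le2. \tag{3}$$

*Step 1: a weighted center.* Take any weights $w_i\ge d/n$ with $\sum_iw_i=10d$. Set $\kappa=10^6d/\gamma$. On the bounded polytope $\{s>0\}$ define
$$B(x)=\sum_i\Big(\frac{\sigma_i}{128\,s_i(x)}\Big)^{\Lambda},\qquad f(x)=\kappa F(x)+B(x)-\sum_iw_i\ln s_i(x).$$
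Let $\hat x$ minimize $f$.

For $x\in\mathcal K$, put $y=(z+63x)/64\in\mathcal K$. Then $s_i(y)\ge\sigma_i/64$, so $B(y)\le2n2^{-\Lambda}\le1$. The convex function $\kappa F+B$ has gradient $\sum_iw_i\nabla s_i/s_i(\hat x)$ at $\hat x$. Its gradient inequality gives
$$\kappa\,(F(\hat x)-F^*)+B(\hat x)+\sum_iw_i\frac{s_i(y)}{s_i(\hat x)}\ \le\ \kappa\,(F(y)-F^*)+11d. \tag{4}$$
The three terms on the left are nonnegative, and the right side is $O(d)$. In particular $B(\hat x)\le2^\Lambda$. Since $s_i(x)\le2s_i(y)$, we get
$$s_i(\hat x)\ge\sigma_i/256\quad\forall i,\qquad\qquad \sum_iw_i\frac{s_i(x)}{s_i(\hat x)}=O(d)\quad\forall x\in\mathcal K. \tag{5}$$
If $x$ minimizes $F$, then $F(y)-F^*\le\gamma F(z)/64$. Also $11d/\kappa\le\gamma F(z)/64$. So (4) yields
$$\hat x\in\mathcal K(\gamma F(z)/32). \tag{6}$$

*Step 2: computing the center.* Write $f(x)=\sum_ig_i(s_i(x))$, where
$$g_i(s)=\kappa(1-s)_+^p+(\sigma_i/128s)^\Lambda-w_i\ln s .$$
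We claim that
$$|g_i'''(s)|\le2\Lambda\,g_i''(s)/s\qquad(s>0). \tag{7}$$
For the last two summands, the absolute ratios of third to second derivative are $(\Lambda+2)/s$ and $2/s$. For the first summand there are two cases.

- If $s\le\Lambda/(2p)$, then $s\le1/2$ and the ratio is at most $2p\le\Lambda/s$.
- If $s>\Lambda/(2p)$, the absolute third derivative is at most
$$\kappa(ps)^3e^{-ps/2}/s^3=O(\kappa e^{-\Lambda/8})/s^3\le w_i/s^3\le g_i''(s)/s.$$

This proves (7).

Let $\bar g_i$ be the $C^2$ function that equals $g_i$ on $[\sigma_i/256,2]$ and is quadratic on each side of this interval. Put $\bar f=\sum_i\bar g_i(s_i)$. We check the hypotheses of Fact 5.

- By (3), (5) and (6), $\hat x$ is a stationary point of $\bar f$, so it minimizes $\bar f$.
- By (7), $\ln\bar g_i''$ is $(512\Lambda/\sigma_i)$-Lipschitz. By (1), $|a_i^\top v|\le\sigma_i\|v\|_M$. So $\nabla^2\bar f$ changes by a factor of at most $e$ over $M$-distance $\varrho=1/(512\Lambda)$.
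- We have $d/(4n)\le\bar g_i''\le\mathrm{poly}(np/\epsilon)$, and $M$ is admissible. So $L_2/L_1\le\mathrm{poly}(np/\epsilon)$.
- By (1) and (6), $\|z-\hat x\|_M\le R$.

Thus $\tilde O(R^{2/3})$ solves give a point $\tilde x$ with $|r_i(\tilde x)-r_i(\hat x)|\le\epsilon/(10^4np)$ for all $i$. This error changes $F$ by at most $\epsilon/10^4\le\gamma F(z)/32$. Therefore $\tilde x\in\mathcal K(\gamma F(z)/16)$, and by (3), $s_i(\tilde x)\ge s_i(\hat x)/2$.

*Step 3: the diameter.* Let $H=\sum_iw_ia_ia_i^\top/s_i(\tilde x)^2$. For $x\in\mathcal K$, the ratios $\rho_i=s_i(x)/s_i(\tilde x)$ lie in $[0,4p]$ by (3). Using (5),
$$\|x-\tilde x\|_H^2=\sum_iw_i(\rho_i-1)^2\le\sum_iw_i(1+4p\rho_i)=O(pd). \tag{8}$$

*Step 4: choosing the weights.* Start with $I=[2n]$. In round $j$, run Steps 1–3 with
$$w_i=\frac dn+\frac{8d}{|I|}\mathbf 1_{i\in I},$$
and call the results $x_j$ and $H_j$. Put $\tau_i=a_i^\top H_j^{-1}a_i/s_i(x_j)^2$. The numbers $w_i\tau_i$ are leverage scores, so they sum to $d$. Hence at least half the rows of $I$ have $\tau_i\le1/4$.

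Estimate every $\tau_i$ within a factor $2$. This takes $\tilde O(1)$ solves with high probability, by the standard random projection method [LS19, Lemma 59]. Delete from $I$ the rows whose estimate is at most $1/2$. At least half of $I$ is deleted, and every deleted row has $\tau_i\le1$. So $I$ is empty after $J=O(\log 2n)$ rounds.

Return $z'=\frac1J\sum_jx_j$ and $M'=J^2\sum_jH_j$. This matrix is admissible by (3). The first claim of (2) follows from convexity, and the third from (8). For the second, a row deleted in round $j$ satisfies
$$\|a_i\|_{M'^{-1}}\le s_i(x_j)/J\le s_i(z').\qquad\blacksquare$$

### Proof of Theorem 1

Let $p^\star$ be the target exponent. The algorithm has three stages.

*Initialization at $p=\Lambda$.* Run Step 4 with all slacks replaced by $1$ and with no minimization. The sum $M_0=\sum_jH_j$ satisfies $\|a_i\|_{M_0^{-1}}\le1$ and $\|v\|_{M_0}^2\le10dJ\|Av\|_\infty^2$. By (3), any point $z$ with scale $\nu$ satisfies (1) with
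$$\gamma=1,\qquad M=(2p/\nu)^2M_0,\qquad R=O(p\sqrt{dJ})=\tilde O(\sqrt d).$$
The least squares solution has $F(z)\le n^{p/2}F^*$. Each call of Lemma 6 gives $F(z')\le F^*+F(z)/16$. So $\tilde O(1)$ calls establish the following invariant:
$$F(z)\le8F^*,\quad\text{and (1) holds with }R=\tilde O(\sqrt{pd}). \tag{9}$$

*Raising $p$, with $\gamma=1$.* Apply Lemma 6, obtaining $F(z')\le\frac32F^*$. Let $p'=\min\{p^\star,\ p(1+1/\ln 3n)\}$, and let $F'$ be the objective for $p'$. Then $p'\le2p$, and
$$\|v\|_{p'}\le\|v\|_p\le e^{1/p'}\|v\|_{p'}\qquad(v\in\mathbb R^n).$$
This has three consequences.

- $F'(z')\le(3/2)^2e\,F'^*\le8F'^*$.
- If $F'(x)\le2F'(z')$, then $F(x)\le2eF(z')\le F^*+10F(z)$. So the new sublevel set in (1) lies inside the one controlled by (2).
- The old scale $\nu$ and a new scale $\nu'$ for $z'$ are both $(1\pm O(1/p))\mathrm{OPT}_p$. The new slacks of $z'$ are at least $\nu'/(2p')$. So its old slacks are at most a constant times its new slacks.

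Hence (9) holds for $p'$, $z'$ and a constant multiple of $M'$. We reach $p^\star$ after $\tilde O(1)$ calls.

*Lowering $\gamma$, with $p=p^\star$.* Apply Lemma 6 and put $\gamma'=\max\{\gamma/2,\epsilon\}$. Then
$$F(z')-F^*\le\gamma F^*/2\le\gamma'F(z')\le10\gamma F(z).$$
The slacks compare as before, so (9) holds for $\gamma'$, $z'$ and a constant multiple of $M'$. The call with $\gamma=\epsilon$ returns a point with $F(z')\le(1+\epsilon)F^*$.

There are $\tilde O(1)$ calls in all, each using $\tilde O((p^\star d)^{1/3})$ solves. This proves (a). For (b), apply (a) with accuracy $\epsilon/3$ and $p=\max\{C_0\ln(3n/\epsilon),\,3\epsilon^{-1}\ln n\}$, and use $\|v\|_\infty\le\|v\|_p\le e^{\epsilon/3}\|v\|_\infty$.

*Passes.* Gradients, Hessians, $H_j$, $|I|$ and $F(z)$ are sums over rows. A row can recompute its $\sigma_i$, $\tau_i$ and $w_i$ from the stored $z$, $\nu$, $|I|$, $x_j$ and $H_j$. So each sum takes one pass, no random estimation is needed, and $O(d^2\log n)$ reals suffice.

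*Bits.* For integer data with the stated size bounds, a nonzero optimum lies between $2^{-\mathrm{poly}(d)}$ and $2^{\mathrm{poly}(d)}$. Make three changes.

1. Choose $\nu$ dyadic. This requires $F(z)$ only to small constant relative error.
2. Round the coefficients $w_i/s_i^2$ of $H_j$ up to powers of two. This at most doubles $H_j$ and keeps $\sum_iw_i\tau_i\le d$.
3. Replace each $\bar g_i$ by a $C^2$ cubic spline. To do so, interpolate rounded values of $\bar g_i''$ linearly on a dyadic grid, and integrate twice from rounded initial values. With inverse-polynomial mesh and rounding errors, the Hessian ratio in Step 2 stays below $3$. By strong convexity, the minimizer moves by less than half the tolerance of Step 2.

The sum of the cubic pieces active at a query point is now a polynomial with a $\mathrm{poly}(d)$-bit description, and one pass computes it exactly. Store these polynomials, the scales, the counts and the $H_j$. Every iterate is a function of the stored bits. $\blacksquare$

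## 3. Pointer chasing

The next lemma is a version for permutations of the Nisan–Wigderson bound [NW93]; see also [AN21]. We include a proof to fix the parameters.

**Lemma 7.** Let $N$ be even, and let $\pi_1,\dots,\pi_T$ be independent uniform permutations of $[N]$. Put $u_0=1$ and $u_t=\pi_t(u_{t-1})$. Suppose the first part of a stream depends only on the $\pi_t$ with $t$ odd, and the rest only on those with $t$ even. Then an algorithm with $S$ bits and at most $(T-1)/2$ passes finds the parity of $u_T$ with probability at most $\frac12+T\sqrt{S/N}$.

*Proof.* Carlen, Lieb and Loss [CLL06, Theorem 1.1] prove that a uniform permutation $\pi$ satisfies
$$\mathbb E\prod_vf_v(\pi(v))\le\prod_v\big(\mathbb E f_v(\pi(v))^2\big)^{1/2}$$
for all nonnegative functions $f_v$. Given a law $Q$ on permutations, take $f_v^2$ to be the density of its marginal $Q_v$ relative to the uniform law. The Gibbs variational inequality then gives
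$$\tfrac12\sum_v\mathrm{KL}(Q_v\|\mathrm{Unif})=\mathbb E_Q\ln\prod_vf_v(\pi(v))\le\mathrm{KL}(Q\|\mathrm{Unif}). \tag{10}$$

Fix the algorithm's random bits. Give the odd-indexed permutations to Alice and the others to Bob. They simulate the algorithm by exchanging its memory state. After padding, the transcript is $\Pi=(m_1,\dots,m_{T-1})$, where the owner of $\pi_t$ sends the $S$-bit message $m_t$.

Let $Z_t=(m_1,u_1,\dots,m_t,u_t)$. This is also the transcript of a protocol, so the two players' inputs are independent given $Z_t$. Let $\Delta_t$ be the expected total variation distance from uniform of the law of $u_{t+1}$ given $Z_t$. Then $\Delta_0=0$.

Let $\psi(v,Z_t)\in[0,1]$ be the distance from uniform of the law of $\pi_{t+2}(v)$ given $Z_t$. Given $Z_t$, the pair $(m_{t+1},u_{t+1})$ is independent of $\pi_{t+2}$. Therefore
$$\Delta_{t+1}=\mathbb E\,\psi(u_{t+1},Z_t)\le\Delta_t+\frac1N\sum_v\mathbb E\,\psi(v,Z_t)\le\Delta_t+\sqrt{I(\pi_{t+2};Z_t)/N}.$$
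The last step uses Pinsker's inequality, Jensen's inequality and (10).

Since $Z_t$ is a function of $\Pi$ and $\pi_1,\dots,\pi_{t+1}$, we have
$$I(\pi_{t+2};Z_t)\le I(\pi_{t+2};\Pi\mid\pi_1,\dots,\pi_{t+1}).$$
By the chain rule, these terms sum to at most $H(\Pi)\le TS$. Cauchy–Schwarz gives $\Delta_{T-1}\le T\sqrt{S/N}$. The output is a function of $Z_{T-1}$, which proves the lemma. $\blacksquare$

We always take $N=64ST^2$, so the success probability is at most $5/8<2/3$.

We encode labels by nearly orthogonal vectors. For a finite set $U$ and $0<\eta<1$, Hoeffding's inequality and a union bound give vectors $\phi_u\in\{\pm1\}^m$, with $m=O(\eta^{-2}\log|U|)$, such that the linear forms $P_u(\xi)=\phi_u^\top\xi/m$ satisfy
$$P_u(\phi_u)=1,\qquad |P_u(\phi_v)|\le\eta\quad(u\ne v).$$

### Proof of Theorem 4

Use variables $\xi_1,\dots,\xi_T\in\mathbb R^m$ and the constant $\xi_0=\phi_1$. The residuals are

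- $P_u(\xi_{t-1})-P_{\pi_t(u)}(\xi_t)$, for $t\in[T]$ and $u\in[N]$;
- $P_u(\xi_T)$, for odd $u\in[N]$.

Each depends on at most one permutation, so the rows can be ordered as in Lemma 7.

If $u_T$ is even, the choice $\xi_t=\phi_{u_t}$ shows that $\mathrm{OPT}_p\le2\eta((T+1)N)^{1/p}$. If $u_T$ is odd, the $T+1$ residuals along the path always sum to $1$, so $\mathrm{OPT}_p\ge(T+1)^{1/p-1}$.

Take $\eta=1/(4K(T+1)N^{1/p})$, so that these bounds differ by a factor $2K$. Given a $K$-approximate solution, one more pass with $O(\log d)$ more bits distinguishes the two cases. By Lemma 7, with $S=O(d^c)$, this requires $\Omega(T)$ passes.

The dimension is $Tm=O(T^{3+4/p}d^{2c/p}\log d)$. It is at most $d$ for some $T=\tilde\Omega(d^{(p-2c)/(3p+4)})$. $\blacksquare$

## 4. The tight lower bound

The encoding above needs about $T^3$ dimensions, because errors of size $\eta$ add up over $T$ steps. To reach $\sqrt d$ passes we must use only about $T^2$.

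We split the chain into $q$ stages and make $q$ copies of each stage. A label travels through the copies specified by a Reed–Solomon codeword. Two different labels share only $O(1)$ copies, and a linear constraint recording this fact cancels almost all the accumulated error. The length grows by a factor $q$, the dimension by about $q^2$, and the error by only a constant factor.

### Gadgets

Fix $0<\eta\le1/100$ and put $\theta=(1+\eta)/(1-\eta)\le e^{2.1\eta}$. Fix $m$ large enough to encode every label set used below.

Let $\pi_1,\dots,\pi_T$ be permutations of $U$, with composition $\pi=\pi_T\circ\dots\circ\pi_1$. An *$(\alpha,\beta)$-gadget* of length $T$ and dimension $D$ consists of

- linear forms $\mu$, $I_u$, $O_u$ ($u\in U$) on $\mathbb R^D$ that do not depend on the permutations;
- a list of linear forms, called *rows*, each depending on at most one $\pi_t$;
- points $x^v\in\{0,\pm1\}^D$ for $v\in U$.

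These must satisfy three conditions.

**(G1)** $\mu(x^v)=I_v(x^v)=O_{\pi(v)}(x^v)=1$. All other values $I_u(x^v)$ and $O_u(x^v)$ lie in $[-\eta,\eta]$.

**(G2)** Every row $g$ satisfies $0\le g(x^v)\le1$ for every $v$.

**(G3)** For every $u$, the form $(1+\alpha)(\mu-I_u)-(\mu-O_{\pi(u)})$ is a nonnegative combination of rows with total weight at most $\beta$.

One can read $\mu$ as total mass, and $I_u$ and $O_u$ as the mass on label $u$ at the input and output. Condition (G3) then says that the mass off the true path grows by a factor of at most $1+\alpha$.

**Lemma 8 (base).** If $\eta T\le1/100$, there is an $(\alpha,1)$-gadget of length $T$ with $2\eta T\le\alpha\le3\eta T$. It has dimension $1+(T+1)m$ and $T|U|$ rows.

*Proof.* The variables are $\mu\in\mathbb R$ and $\xi_0,\dots,\xi_T\in\mathbb R^m$. Put $I_u=P_u(\xi_0)$ and $O_u=P_u(\xi_T)$. The point $x^v$ has $\mu=1$ and $\xi_t=\phi_{v_t}$, where $v_0=v$ and $v_t=\pi_t(v_{t-1})$. This gives (G1).

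The rows are
$$g_{t,u}=\frac{\theta\,(\mu-P_u(\xi_{t-1}))-(\mu-P_{\pi_t(u)}(\xi_t))}{5\eta}.$$
At $x^v$, both brackets vanish if $u=v_{t-1}$. Otherwise both lie in $[1-\eta,1+\eta]$, because $\pi_t$ is injective. The numerator then lies in $[0,4\eta/(1-\eta)]$. This gives (G2).

Along the path $u=u_0,u_1,\dots,u_T$ we have the telescoping identity
$$\sum_{t=1}^T5\eta\,\theta^{T-t}g_{t,u_{t-1}}=\theta^T(\mu-I_u)-(\mu-O_{\pi(u)}).$$
This is (G3), with $\alpha=\theta^T-1$ and total weight at most $5\eta T\theta^T\le1$. $\blacksquare$

**Lemma 9 (amplification).** Let $q$ be prime, and let $0\le h<q$ be an integer with $|U|\le q^{h+1}$. Suppose that
$$q\eta\le\alpha\le\frac1{36q^2},\qquad\beta\ge1.$$
Suppose we can construct $(\alpha,\beta)$-gadgets of length $T$ over $U\times U$, with dimension $D$ and $n_0$ rows. Then we can construct $((h+7)\alpha,\,11q\beta)$-gadgets of length $qT$ over $U$. They have dimension $q^2D+2m+1$ and at most $q^2n_0+(q+2)|U|^2$ rows.

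*Proof.* Put $\alpha'=(h+7)\alpha$ and $\lambda=\theta(1+\alpha)$. We have
$$\ln(\theta\lambda^q)\le2.1\eta(q+1)+q\alpha\le(q+5)\alpha,\qquad ((q+5)\alpha)^2\le\alpha.$$
Since $e^y\le1+y+y^2$ on $[0,1]$, it follows that
$$\theta\lambda^q\le1+(q+6)\alpha\le2. \tag{11}$$

Assign to the labels $k\in U$ distinct polynomials of degree at most $h$ over $\mathbb F_q$. Let $\chi_1(k),\dots,\chi_q(k)$ be the values of the polynomial of $k$ at the $q$ field elements. Two distinct labels agree in at most $h$ positions.

*Variables.* Split the $qT$ permutations into $q$ consecutive stages of length $T$. Let them act on $U\times U$ through the second coordinate, so that the first coordinate remembers the starting label.

For each stage $t\in[q]$ and each $j\in\mathbb F_q$, take a copy of the gadget for stage $t$ on fresh variables. Denote its forms by $\mu^{t,j}$, $I^{t,j}_{(k,u)}$ and $O^{t,j}_{(k,u)}$. Add variables $\mu\in\mathbb R$ and $\xi,\xi'\in\mathbb R^m$, and put $I_u=P_u(\xi)$ and $O_u=P_u(\xi')$.

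*Points.* Let $v_t$ be the image of $v$ after $t$ stages. In $x^v$, set $\mu=1$, $\xi=\phi_v$ and $\xi'=\phi_{v_q}$. In copy $(t,\chi_t(v))$, use that gadget's point for the label $(v,v_{t-1})$. Set all other copies to zero. Then (G1) holds.

*Rows.* Keep the rows of all copies. They satisfy (G2), since they vanish on unused copies.

For $t\in[q]$ define
$$X_t(k,u)=\mu-I^{t,\chi_t(k)}_{(k,u)},\qquad Y_t(k,u)=\mu-O^{t,\chi_t(k)}_{(k,u)},\qquad E_t(k)=\mu-\mu^{t,\chi_t(k)}.$$
Also put $Y_0(k,k)=\mu-I_k$ and $X_{q+1}(k,u)=\mu-O_u$. Add the *transfer rows*
$$\tfrac12\big(\theta\,Y_t(k,u)-X_{t+1}(k,u)\big)\qquad(0\le t\le q;\ k,u\in U;\ u=k\text{ if }t=0)$$
and the *code rows*
$$G_k=(1+\alpha'-\theta\lambda^q)(\mu-I_k)+\theta\alpha\sum_{t=1}^q\lambda^{q-t}E_t(k)\qquad(k\in U).$$
None of the new rows depends on the permutations.

*(G2) for transfer rows.* At $x^v$, each $X$ and each $Y$ is either $0$ or in $[1-\eta,1+\eta]$. If $Y_t(k,u)=0$, then $(k,u)=(v,v_t)$, so $X_{t+1}(k,u)=0$ too. Otherwise $\theta Y_t(k,u)\in[1+\eta,2]$. In both cases the row lies in $[0,1]$.

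*(G2) for code rows.* We have $G_k(x^k)=0$. At $x^v$ with $v\ne k$, each $E_t(k)$ is $0$ or $1$, and at least $q-h$ of them equal $1$. By (11), the first coefficient of $G_k$ lies between $-(q-h-1)\alpha$ and $\alpha'$. Hence
$$G_k(x^v)\ge-(q-h-1)(1+\eta)\alpha+(q-h)\alpha\ge(1-q\eta)\alpha\ge0,$$
$$G_k(x^v)\le2\alpha'+2q\alpha\le16q\alpha\le1.$$

*(G3).* Fix $k$, and let $k_t$ be its image after $t$ stages. Abbreviate $X_t=X_t(k,k_{t-1})$, $Y_t=Y_t(k,k_t)$ and $E_t=E_t(k)$. Apply (G3) in copy $(t,\chi_t(k))$ to the label $(k,k_{t-1})$. It shows that
$$C_t:=(1+\alpha)(X_t-E_t)-(Y_t-E_t)=(1+\alpha)X_t-Y_t-\alpha E_t$$
is a nonnegative combination of rows with weight at most $\beta$. Now
$$G_k+\sum_{t=0}^q\lambda^{q-t}(\theta Y_t-X_{t+1})+\theta\sum_{t=1}^q\lambda^{q-t}C_t=(1+\alpha')Y_0-X_{q+1},$$
because the coefficients of $X_t$, $Y_t$ and $E_t$ cancel for every $t\in[q]$. The right side is the form required by (G3). By (11), the total weight is at most $1+4(q+1)+2q\beta\le11q\beta$. $\blacksquare$

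### Proof of Theorem 2

We may assume $\delta\le1/2$. We may also assume $\epsilon\ge d^{-1/2}$, since decreasing $\epsilon$ only makes the problem harder. Implied constants below may depend on $c$ and $\delta$.

*Parameters.* Choose a prime $q\in[d^{\delta/10},2d^{\delta/10}]$, and set
$$L=\max\{0,\lfloor\log_q(1/\epsilon)\rfloor-5\},\qquad T_0=\big\lfloor(d/q^{2L+7})^{1/3}\big\rfloor,\qquad\eta=\frac1{T_0q^3},\qquad T=T_0q^L.$$
Then $L\le5/\delta$. For large $d$ we have $q^{2L+10}\le d$, so $T_0\ge q$. Also $q^L\ge1/(\epsilon q^6)$, which gives
$$T\ge\tfrac12(d/\epsilon)^{1/3}q^{-13/3}. \tag{12}$$
Put $S=\lceil d^c\rceil+1$ and $N=64ST^2$. Since $N^{2^L}=d^{O(1)}$, some constant $h$ satisfies $q^{h+1}\ge N^{2^L}$. For the same reason we can take $m=O(T_0^2q^6\log d)$.

*The gadget.* Apply Lemma 8 with length $T_0$ over the label set $[N]^{2^L}$. Then apply Lemma 9 a total of $L$ times. After $j$ applications,
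$$q\eta\le2q^{-3}\le\alpha\le3(h+7)^jq^{-3}\le\frac1{36q^2}$$
for large $d$, so the hypotheses of Lemma 9 always hold.

The result is a gadget of length $T$ over $[N]$ with $\alpha\le1$ and $\beta=(11q)^L$. It has $d^{O(1)}$ rows. Its dimension is
$$O(q^{2L}T_0m)=O(q^{2L+6}T_0^3\log d)=O(d\log d/q)\le d.$$
Pad it to dimension $d$ with unused variables.

We also have $\epsilon(\beta+3)\le1/5$. For $L=0$ this follows from $\epsilon\le1/20$, and for $L\ge1$ it follows from $\epsilon\le q^{-L-5}$.

*The instance.* Create a residual $1-2g(x)$ for each of the following affine functions $g$:

- every row of the gadget;
- $I_1-\mu$;
- $\mu-O_u-\frac12$, for each odd $u\in[N]$;
- $(1+x_j)/2$, for each coordinate $j\in[d]$.

If $\pi(1)$ is even, every such $g$ lies in $[0,1]$ at $x^1$. So $\mathrm{OPT}_\infty\le1$.

Now suppose $\pi(1)$ is odd, and let $x$ have objective value at most $1+2\tau$, where $\tau\ge0$. Then $g(x)\ge-\tau$ for every $g$. By (G3),
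$$\tfrac12-\tau\le(\mu-O_{\pi(1)})(x)\le(1+\alpha)(\mu-I_1)(x)+\beta\tau\le(\beta+2)\tau .$$
Hence $\mathrm{OPT}_\infty\ge1+1/(\beta+3)\ge1+5\epsilon$.

*Rounding.* All entries have magnitude $O(1/\eta)=d^{O(1)}$. Round them to $O(\log d)$ bits, with error at most $d^{-2}$. The residuals $-x_j$ are unchanged, so every point with objective value at most $2$ has $\|x\|_\infty\le2$. At such points each residual changes by at most $3/d\le\epsilon$. After rounding,
$$\mathrm{OPT}_\infty\le1+\epsilon\ \text{ if }\pi(1)\text{ is even},\qquad \mathrm{OPT}_\infty\ge1+4\epsilon\ \text{ if }\pi(1)\text{ is odd}. \tag{13}$$

*Conclusion.* Since $(1+\epsilon)^2<1+4\epsilon$, a $(1+\epsilon)$-solution reveals the parity of $\pi(1)$ with one more pass and one more bit. Every row depends on at most one permutation, so the stream can be ordered as in Lemma 7. The number of passes therefore exceeds $(T-3)/2$. By (12) and $q^{13/3}=O(d^{13\delta/30})$, this is at least $d^{-\delta}(d/\epsilon)^{1/3}$ for large $d$. $\blacksquare$

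### Proof of Corollary 3

Use the instances above with $\delta/2$ in place of $\delta$.

(a) Take $\epsilon=d^{-1/2}$. Minimize $t$ subject to $-t\le a_i^\top x-b_i\le t$ for all $i$, and $t\le4$. By (13), additive error $\epsilon$ distinguishes the two cases. The feasible region lies in $[-4,4]^{d+1}$. Since $\|b\|_\infty\le2$, it contains a ball of radius $1/\mathrm{poly}(d)$ around $(x,t)=(0,3)$.

(b) A $(1+1/p)$-solution for $\ell_p$ is a $(1+1/p)n^{1/p}$-approximate solution for $\ell_\infty$. For $n\le d^C$ and $p\ge C'\log d$ with $C'$ large, this factor is at most $1+\epsilon$, where $\epsilon=O(\log d/p)\le1/20$. Now apply Theorem 2. $\blacksquare$
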